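\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,times,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ca}{\mathcal C}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ddc}{\sqrt{-1}\partial\bar\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
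\newcommand{\vp}{\varphi}
\newcommand{\head}[1]{\par\addvspace{\baselineskip}\noindent\textbf{#1}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title{Convergence of the Calabi flow on polarized manifolds\\
with bounded Sobolev constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study smooth Calabi flows on polarized manifolds of any dimension
under a uniform Sobolev--Poincar\'e inequality, with no assumption on
the curvature. Along every sequence of times tending to infinity, a
subsequence of the translated flows converges smoothly, through
holomorphic embeddings fixed in time, to a flow of extremal K\"ahler
metrics on a smooth affine variety. Neither volume nor Calabi energy is
lost, and the variety is open and dense in the Gromov--Hausdorff limit.
The proof rests on time-independent estimates for holomorphic sections
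and on a local regularity theorem for the Calabi flow.
\end{abstract}

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

Calabi \cite{Calabi} proposed his flow as a way to find extremal
K\"ahler metrics. Donaldson \cite{Donaldson} conjectured how it should
behave for large time. In the hardest of his four cases the complex
manifold degenerates, and one should still be able to extract an
algebraic limit. On surfaces the flow is now known to exist for all time
\cite{CLWZ}, and Li--Wang--Zheng \cite{LWZ2} proved that it subconverges
to an extremal orbifold when the Sobolev constants stay bounded. In
higher dimensions, the smooth convergence theorems known to us assume
a curvature bound, or closeness to a canonical metric. This paper proves
smooth subconvergence in every dimension from a Sobolev bound.

Let $X$ be a connected projective manifold of dimension $n\ge2$ and let
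$L$ be ample. Let $\omega(t)\in2\pi c_1(L)$ be a smooth solution of
\begin{equation}\label{eq:flow}
 \partial_t\omega=\ddc S,\qquad t\in[0,\infty),
\end{equation}
where $S$ is the complex scalar curvature. Let $dV$ be the multiple of
$\omega^n$ of mass one, let $\av f:=\int f\,dV$, and put
$\gamma:=n/(n-1)$. Our only further hypothesis is that
\begin{equation}\label{eq:sob}
 \|f-\av f\|_{L^{2\gamma}(dV)}^2\le A\int_X|\nabla f|^2\,dV
\end{equation}
for all smooth $f$, with $A$ independent of $t$. The Calabi energy is
$\Ca(\omega):=\int(S-\bar S)^2dV$, where $\bar S:=\av S$.

\head{Difficulties in higher dimensions.}
The Calabi energy bounds the curvature in $L^2$. This norm is scale
invariant when $n=2$, which leads to finitely many concentration points
and to ALE models for them. When $n\ge3$ the bound becomes weaker under
every blow-up, and both tools disappear. The difference is real: on
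$\C\PP^{10}$ the flow can become singular in finite time \cite{OpenAI}.
There is no Ricci bound either, so at the outset we do not know that the
metrics are regular on even one ball of definite size.

We therefore do not begin with a metric limit. We first construct the
limit as a complex variety, then show that the limiting potential is
regular, and only at the end estimate the curvature of the flow.

\head{The main theorem.}
\begin{theorem}\label{thm:main}
Assume \eqref{eq:flow} and \eqref{eq:sob}, and let $t_j\to\infty$. After
passing to a subsequence, there are a connected smooth affine variety
$U$ of dimension $n$, an exhaustion $U_j\Subset U$, and holomorphic
embeddings $\Phi_j:U_j\to X$ with the following properties.
\begin{enumerate}[label=\textup{(\Roman*)}]
\item The flows $\Phi_j^*\omega(t_j+\tau)$ converge in
$C^\infty_{\rm loc}(U\times\R)$ to a Calabi flow $\omega_\infty(\tau)$.
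\item Every $\omega_\infty(\tau)$ is extremal and has bounded scalar
curvature. The real holomorphic field $W:=\frac12\nabla S_\infty$ does
not depend on $\tau$, and
$\partial_\tau\omega_\infty=\mathcal L_W\omega_\infty$.
\item For every $\tau$,
\[
 \int_U\omega_\infty^n=\int_X\omega^n,\qquad
 \int_U(S_\infty-\bar S)^2\,dV_\infty=\lim_{t\to\infty}\Ca(\omega(t))
 =\inf_{\omega'\in2\pi c_1(L)}\Ca(\omega').
\]
\item For fixed $\tau$, the spaces $(X,\omega(t_j+\tau))$ are
Gromov--Hausdorff precompact. Each of their limits contains
$(U,\omega_\infty(\tau))$ as an open dense subset, by a local isometry,
and the complement has zero $2n$-dimensional Hausdorff measure.
\item For some $k\ge1$, the section ring $\bigoplus_mH^0(X,mkL)$
converges through $\Phi_j$ to a graded integral domain
$\bigoplus_m\mathcal R_m$ with $\mathcal R_m\subset\mathcal O(U)$ and
$\dim\mathcal R_m=h^0(X,mkL)$.
\end{enumerate}
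\end{theorem}

The infimum in (III) vanishes when $(X,L)$ is K-semistable
\cite{LiWang,Hisamoto}. This gives the following consequence.

\begin{corollary}
If in addition $(X,L)$ is K-semistable, then $\omega_\infty$ is a
stationary metric of constant scalar curvature $\bar S$.
\end{corollary}

\begin{remark}
The theorem leaves several questions open. We do not show that the
singular set has codimension four, that $\bigoplus\mathcal R_m$ is
finitely generated, or that the limit is independent of the sequence.
We also need a polarization. For $n=2$ the results of \cite{LWZ2,LWZ4}
are therefore more precise than ours.

Inequality \eqref{eq:sob} is the Sobolev inequality of \cite{LWZ2}
together with a lower bound for the first eigenvalue. On surfaces this
lower bound is automatic. Indeed, normalized eigenfunctions with
eigenvalues tending to zero would be uniformly bounded, and would
converge on the connected regular locus of the limit in \cite{LWZ2} to a
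constant of mean zero and norm one. We do not know whether it is
automatic for $n\ge3$.
\end{remark}

\head{Outline of the proof of Theorem~\ref{thm:main}.}
\step{Holomorphic sections.}
The $L^2$ norm of a section of $K_X+kL$ grows quickly if the section is
concentrated on a set of small volume. A suitable norm of a section of
$-K_X+kL$ decays quickly in the same situation. Their product is a
section of a power of $L$, whose size changes at a bounded rate. Hence
neither section can concentrate (Proposition~\ref{prop:sections}).

\step{The limit variety.}
Non-concentration transfers the volume of $\omega(t)$ to a twisted
K\"ahler--Einstein metric, which has a Ricci lower bound. One regular
ball of this metric produces a rational map $X\dashrightarrow\PP^n$ that
does not degenerate. The limit of these branched covers is $U$.

\step{The limit potential.}
At late times $S$ is a bounded function plus a term that is small in
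$L^2$. Elliptic estimates then hold outside a set of small volume. They
show that the potentials converge uniformly to a $C^{2,\beta}$ limit.

\step{Local regularity.}
Theorem~\ref{thm:local} turns this into smooth convergence. Near a
quadratic potential, the flow equation is the biharmonic heat equation
with a nonlinear term $-|\nabla F|^2$, where $F$ is the logarithm of the
volume form. This term could a priori be as large as the linear ones.
The evolution of a Gaussian-weighted volume gives an inequality in the
opposite direction, which forces it to be of lower order.

\head{Relation to earlier work.}
The problem, and the use of comparison maps fixed in time, come from
\cite{LWZ2}. Convergence in higher dimensions under a scalar curvature
bound was studied in \cite{LWZ0}. Lemma~\ref{lem:potential} sharpens an
estimate of \cite{LWZ1}. Two ideas are taken from Chen--Li--Wang--Zheng
\cite{CLWZ}, who use them on surfaces over finite time intervals: the
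comparison of the flow with weak geodesics, and the differential
inequality for a weighted volume \cite[Lemma~3.2.1]{CLWZ}. We use the
latter with holomorphic sections as weights, which makes it uniform in
time. The Bochner computation in Lemma~\ref{lem:gradient} is that of
Chen--Cheng \cite{CC}. The lower bound for the potentials in
Proposition~\ref{prop:limit} adapts Demailly's approximation argument.
The iteration in Section~\ref{sec:local} follows the scheme of
Caffarelli \cite{CaCa} and Savin \cite{Savin} for second order equations.

\head{Organization of the paper.}
Section~\ref{sec:prelim} collects basic estimates.
Sections~\ref{sec:sections}--\ref{sec:local} carry out the four steps
above, and Section~\ref{sec:proof} completes the proof.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation and constants}

We write the metric on $L$ as $e^{-\vp}$, with $\omega=\ddc\vp$ and
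$\partial_t\vp=S$. We set $\Delta:=g^{p\bar q}\partial_p\partial_{\bar q}$
and $\langle\nabla f,\nabla f'\rangle:=\re g^{p\bar q}f_pf'_{\bar q}$,
and $\nabla\nabla f$ is the $(2,0)$ Hessian. Integrals, volumes and the
norms $\|\cdot\|_p$ refer to $dV$ unless another measure is shown.
Lebesgue measure on $\C^n$ is $\lambda$, and $\omega_0:=\ddc|z|^2$. A
subscript $0$ on $\Delta$, $\nabla$ or $\tr$ refers to $\omega_0$.

Sections of $\pm K_X+kL$ are measured with $\vp$ and $dV$. If
$\Omega\in H^0(K_X+kL)$ and $\sigma\in H^0(-K_X+kL)$, then off the zero
sets
\[
 \ddc\log|\Omega|^2=\Ric-k\omega,\qquad
 \ddc\log|\sigma|^2=-\Ric-k\omega .
\]
The measure $|\Omega|^2dV$ depends on $\vp$ only through the factor
$e^{-k\vp}$. We fix
\[
 a:=\frac1{2n+2}.
\]
Constants $C,c>0$ may depend on the flow and on data already fixed, but
not on the time or on $j$. We have
$\frac d{dt}\Ca=-2\|\nabla\nabla S\|_2^2$, and
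$\|\Ric\|_2^2-\|S\|_2^2$ is a cohomological constant. Hence
\begin{equation}\label{eq:ric}
 \|S\|_2+\|\Ric\|_2\le C .
\end{equation}

\subsection{Consequences of the Sobolev inequality}

The following facts are standard consequences of \eqref{eq:sob}, by the
iterations of Moser and De Giorgi and the resulting lower bound for the
Green function. The inequalities for $\Delta$ may hold in the sense of
distributions.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item If $\Delta f\ge-e$ with $e\ge0$, then $\|f-\av f\|_1\le C\|e\|_1$.
If $e$ is constant, then also $\sup f\le\av f+Ce$.
\item If $v\ge0$ and $\Delta v\ge-lv$ with $l\ge1$, then
$\sup v\le Cl^n\|v\|_1$.
\item If $\mu:=\Vol\{f\ne0\}\le\frac12$, then
$\|f\|_{2\gamma}\le C\|\nabla f\|_2$, and so
$\|f\|_2^2\le C\mu^{1/n}\|\nabla f\|_2^2$.
\item If $\Delta f\ge-n$ on $\{f>0\}$ and $\mu:=\Vol\{f>0\}\le\frac12$,
then $\sup f\le C\mu^{1/n}$. This uses only the first inequality in (S3).
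\end{enumerate}

\begin{lemma}\label{lem:potential}
If $|t'-t|\le1$, then $\sup_X|\vp(t')-\vp(t)|\le C|t'-t|^{1/(n+1)}$.
\end{lemma}
\begin{proof}
Put $h:=|t'-t|$ and $f:=\vp(t')-\vp(t)$, and work at time $t$. The
Mabuchi distance $d_2$ between the two potentials is at most $Ch$.
Darvas \cite[Theorem~3]{Darvas} proved $\|f\|_2\le Cd_2$. So
$\Vol\{f>Ch^{1/(n+1)}\}\le\frac12h^{n/(n+1)}$. Since $\Delta f\ge-n$,
(S4) gives the upper bound. Exchange $t$ and $t'$ for the lower bound.
\end{proof}

\subsection{The scalar curvature at late times}

Two smooth potentials $\vp_0,\vp_1$ are joined by Chen's weak geodesic
\cite{Chen}. Its end velocities satisfy
$\dot\vp_0\le\vp_1-\vp_0\le\dot\vp_1$ and
$|\dot\vp_i|\le\sup|\vp_1-\vp_0|$. They have the same distribution with
respect to $dV_{\vp_0}$ and $dV_{\vp_1}$, and their $L^2$ norm is $d_2$
\cite{Berndtsson,Darvas}. Let $\mathcal M$ be the functional with
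differential $-\int\delta\vp\,S\,dV$. It differs from the Mabuchi energy
by a functional that is affine on geodesics. By Berman--Berndtsson
\cite{BB},
\begin{equation}\label{eq:BB}
 \mathcal M(\vp_1)-\mathcal M(\vp_0)\ge-\int\dot\vp_0\,S_{\vp_0}\,dV_{\vp_0}.
\end{equation}

\begin{lemma}\label{lem:scalar}
There is a constant $B$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $S(t)=v+e$ with $v,e$ smooth, $|v|\le B$, and $\|e\|_2\to0$ as
$t\to\infty$.
\item Fix $h\in(0,1]$ and put $f:=\vp(t+h)-\vp(t)$. As $t\to\infty$,
$(f+Bh)_-\to0$ in $L^2(dV_t)$ and $(f-Bh)_+\to0$ in $L^2(dV_{t+h})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $E(t):=\|S(t)\|_2^2$. This function decreases, and
$\frac d{dt}\mathcal M=-E$. Let $hv_h$ be the initial velocity of the
geodesic from $\vp(t)$ to $\vp(t+h)$. Then $\|v_h\|_2^2\le E(t)$, while
\eqref{eq:BB} gives $\int v_hS\ge E(t+h)$. Therefore
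\[
 \|v_h-S(t)\|_2^2\le2\bigl(E(t)-E(t+h)\bigr)\longrightarrow0 .
\]
Lemma~\ref{lem:potential} bounds $v_1$. A smooth truncation of $S$ now
gives (i). It follows that $\|(|v_h|-B)_+\|_2\to0$, and the same holds
for the terminal velocity. This gives (ii).
\end{proof}

\subsection{Two integral identities}

Call $w=e^G$ \emph{admissible} if there is a Lipschitz function $y\ge0$
such that $G$ is smooth on $\{y>0\}$, $w\le Cy^4$, and
$|\nabla^lG|\le Cy^{-l}$ for $1\le l\le3$. These constants play no role
in the estimates. Below, $y$ is a cutoff or the norm of a holomorphic
section. The form $\beta:=\ddc G$ is always taken on $\{y>0\}$.

\begin{lemma}\label{lem:identity}
For admissible $w$, put $N(w):=\int|\nabla\nabla w|^2/w$. Then
\begin{align}
 N(w)&=\int w\bigl[(\Delta G)^2-(\Ric+\beta)(\nabla G,\nabla G)\bigr],
 \label{eq:id1}\\
 \int(S+\Delta G)\,\Delta w
 &=\int w\bigl[(\Delta G)^2+\langle\Ric+\beta,\beta\rangle\bigr]-N(w).
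 \label{eq:id2}
\end{align}
If $e^{G/2}$ is admissible, $G\le C$ and $\|\beta\|_2\le C$, then
\begin{equation}\label{eq:L4}
 \int e^G|\nabla G|^4\le C'.
\end{equation}
\end{lemma}
\begin{proof}
Cutting off at $y\approx\eps$ produces bounded errors on sets whose
volume tends to zero, so we may integrate by parts freely. In a unitary
frame put $\Pi:=\re G_{pq}G_{\bar p}G_{\bar q}$. Integrate the
divergences of $w|\nabla G|^2G_{\bar p}$ and $wG_{pq}G_{\bar p}$, using
$G_{pq\bar q}=(\Delta G)_p+R_{p\bar q}G_q$. This gives
\begin{gather*}
 \int w\bigl[|\nabla G|^4+\Delta G|\nabla G|^2+\Pi
   +\beta(\nabla G,\nabla G)\bigr]=0,\\
 \int w\bigl[|\nabla\nabla G|^2+\Pi-(\Delta G)^2-\Delta G|\nabla G|^2
   +\Ric(\nabla G,\nabla G)\bigr]=0.
\end{gather*}
Their sum is \eqref{eq:id1}. For a closed real $(1,1)$-form $\alpha$ one has
\[
 \int\tr\alpha\,\Delta w=\int\langle\alpha,\ddc w\rangle
 =\int w\bigl[\langle\alpha,\beta\rangle+\alpha(\nabla G,\nabla G)\bigr].
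\]
Taking $\alpha=\Ric+\beta$ gives \eqref{eq:id2}.

Let $\mathcal T$ be the integral in \eqref{eq:L4}. Apply \eqref{eq:id1}
to $e^{bG}$ with $b=1$ and $b=\frac12$. By \eqref{eq:ric} and
Cauchy--Schwarz,
$\int e^{G}|G_{pq}+bG_pG_q|^2\le C+C\mathcal T^{1/2}$ in both cases.
Subtracting the two tensors gives $\mathcal T\le C+C\mathcal T^{1/2}$.
\end{proof}

We use H\"ormander's theorem in the following form \cite{Demailly}. Let
$e^{-\Psi}$ be a possibly singular metric on a line bundle over $X$, with
$\ddc\Psi$ bounded below by a K\"ahler form. Let $\alpha$ be a
$\bar\partial$-closed $(n,1)$-form with values in this bundle. Suppose
$\ddc\Psi\ge\vartheta$ near the support of $\alpha$, for a smooth
positive form $\vartheta$. Then $\bar\partial v=\alpha$ has a solution with
$\int|v|^2e^{-\Psi}\le\int|\alpha|_\vartheta^2e^{-\Psi}$.

\section{Holomorphic sections along the flow}\label{sec:sections}

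\subsection{Non-concentration}

\begin{lemma}\label{lem:adjoint}
Let $e^{-\psi}$ be a fixed metric on $K_X+kL$. Assume either that it is
smooth with $\ddc\psi\ge0$, or that $\psi=\log\sum|\Omega_i|^2$ for
holomorphic sections $\Omega_i$. Define $w$ by $w\,dV=e^{\psi-k\vp}$, and
put $Z:=\int w$. Then $\|\log w-\av\log w\|_1\le C$, and
\begin{equation}\label{eq:adjoint}
 \int_t^{t+1}\frac1Z\int_X\Bigl(\frac{|\nabla w|^2}w
 +w\tr_\omega\ddc\psi\Bigr)\le C .
\end{equation}
Moreover, $\av\log w\ge\log Z-C$ on a subset of $[t,t+1]$ of measure at
least $\frac12$. The constant depends on $k$ but not on $\psi$.
\end{lemma}
We call the times in this subset \emph{good} for $\psi$.
\begin{proof}
We have $\Delta\log w=S-kn+\tr\ddc\psi$, so (S1) gives the first claim.
Using $\int\Delta w=0$,
\[
 Z'=-k\int Sw
 =k\int\Bigl(\frac{|\nabla w|^2}w+w\tr\ddc\psi\Bigr)-k^2nZ .
\]
By Lemma~\ref{lem:potential}, $\log Z$ changes by at most $C$ in unit
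time. This proves \eqref{eq:adjoint}. For at least half of the times we
therefore have $\|\nabla\sqrt w\|_2^2\le CZ$, and hence
$\|w\|_\gamma\le CZ$. At such times $w\ge Z/2$ on a set of volume at
least $c$. The first claim then bounds $\av\log w$ from below.
\end{proof}

\begin{proposition}\label{prop:sections}
Fix $k,k'\ge1$. Let $\Omega\in H^0(K_X+kL)$ and $\sigma\in H^0(-K_X+k'L)$
be nonzero, and put $s:=\sigma\Omega$. For all $t\ge0$,
\begin{equation}\label{eq:sections}
 \|\Omega\|_2^{2a}\int|\sigma|^{2a}|s|^4\le C\sup_X|s|^{2a+4},\qquad
 \av\log|\Omega|^2\ge\log\|\Omega\|_2^2-C .
\end{equation}
The constant does not depend on $\Omega$ or $\sigma$.
\end{proposition}
\begin{proof}
\step{Step 1: A differential inequality.}
The weight $w:=|\sigma|^{2a}|s|^4$ is admissible, with
$\beta=-a\Ric-\kappa\omega$ and $\kappa:=ak'+2(k+k')$. Put $I:=\int w$.
Since $\partial_tdV=\Delta S\,dV$,
\[
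 I'=(1+a)\int S\Delta w-\kappa\int Sw .
\]
Here $S+\Delta G=(1-a)S-\kappa n$, so \eqref{eq:id2} gives
\[
 (1-a)\int S\Delta w\le\int w\bigl[a^2S^2-a(1-a)|\Ric|^2+C|S|+C\bigr].
\]
As $|\Ric|^2\ge S^2/n$ and $a<1/(n+1)$, we get $I'\le CI-c\int S^2w$.
Also $4\|\nabla\sqrt w\|_2^2=\int w(aS+\kappa n)$. Hence
\begin{equation}\label{eq:logI}
 (\log I)'\le C-\|\nabla\sqrt w\|_2^2/I .
\end{equation}

\step{Step 2: Concentration forces decay.}
Define
\[
 \nu:=(a+2)\log\sup|s|^2-a\log\|\Omega\|_2^2,\qquad
 \Lambda:=\log I-\nu .
\]
By Lemma~\ref{lem:potential}, $\nu$ changes by at most $C$ in unit time.
So $\Lambda$ increases by at most $C$ in unit time. Note that
\begin{equation}\label{eq:avw}
 \av\log w=(a+2)\av\log|s|^2-a\av\log|\Omega|^2 .
\end{equation}
At a good time for $\log|\Omega|^2$ this is at most $\nu+C$. Suppose that
$\Lambda\ge\Lambda_0$ at such a time, with $\Lambda_0$ large. By (S1),
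$\|\log w-\av\log w\|_1\le C$, so $\Vol\{w>I/4\}\le C/\Lambda_0$. The
function $(\sqrt w-\sqrt I/2)_+$ has $L^2$ norm at least $\sqrt I/2$.
By (S3),
\[
 \|\nabla\sqrt w\|_2^2\ge c\Lambda_0^{1/n}I .
\]

If $\Lambda(t+1)>\Lambda_0+C$, then $\Lambda\ge\Lambda_0$ on all of
$[t,t+1]$. In that case \eqref{eq:logI} gives
$\Lambda(t+1)\le\Lambda(t)+C-c\Lambda_0^{1/n}\le\Lambda(t)$ for a
suitable $\Lambda_0$. Thus $\Lambda\le\max\{\Lambda(0),\Lambda_0\}+C$ for
all time. Finally, $\Lambda(0)$ is unchanged when $\sigma$ or $\Omega$ is
multiplied by a constant, so it is bounded by compactness. This is the
first inequality.

By Jensen's inequality, \eqref{eq:avw} is now at most $\nu+C$ at every
time. By (S1), $\av\log|s|^2\ge\log\sup|s|^2-C$. The second inequality
follows.
\end{proof}

\subsection{A nondegenerate map to projective space}

For $s_0,\dots,s_n\in H^0(X,kL)$, put $\rho:=\sum|s_i|^2$ and
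\[
 J:=s_0^{n+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0)
 \in H^0(K_X+(n+1)kL).
\]
Let $\chi$ be the pullback of the Fubini--Study form by
$[s_0:\dots:s_n]$. Off the base locus,
\begin{equation}\label{eq:FS}
 \chi=k\omega+\ddc\log\rho,\qquad |J|^2dV=c_n\,\rho^{n+1}\chi^n .
\end{equation}
Fix $k_0$ such that $K_X+k_0L$ is ample and $-K_X+k_0L$ has a section
$\sigma_0\ne0$.

\begin{proposition}\label{prop:map}
Let $t_j\to\infty$. After passing to a subsequence, there are $k$, $c>0$
and sections $s_0,\dots,s_n\in H^0(X,kL)$, depending on $j$, such that
$\sup\rho=1$ and $\|J\|_2\ge c$ at time $t_j$.
\end{proposition}
\begin{proof}
\step{Step 1: An auxiliary metric.}
By the Aubin--Yau theorem there is a metric $e^{-\psi}$ on $K_X+k_0L$ with
\[
 \eta:=\ddc\psi>0,\qquad \eta^n=e^{\psi-k_0\vp(t_j)} .
\]
Then $\Ric\eta=-\eta+k_0\omega(t_j)\ge-\eta$. By
Lemma~\ref{lem:potential} it suffices to prove the proposition at some
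time in $[t_j,t_j+1]$. We work at a good time for $\psi$. Then
$\|\log(\eta^n/dV)\|_1\le C$, so for all Borel sets $E$ and all $M>0$,
\begin{equation}\label{eq:ac}
 \Vol E\le e^M\eta^n(E)+C/M .
\end{equation}

Take a maximal $1$-separated set $\{x_i\}$ for $\eta$, and put
$\mu_i:=\Vol B_\eta(x_i,1)$. The balls $B_\eta(x_i,2)$ have bounded
overlap by Bishop--Gromov. Apply \eqref{eq:sob} to $\eta$-Lipschitz
cutoffs of these balls and sum:
\[
 \sum_i\mu_i^{1-1/n}\le C\int(1+\tr_\omega\eta)\le C .
\]
Since $\sum\mu_i\ge1$, some $\mu_i$ is at least $c$. By \eqref{eq:ac},
$\eta$ is noncollapsed at this point $x_i$.

\step{Step 2: A chart of definite volume.}
Pass to a pointed Gromov--Hausdorff limit of $(X,\eta,x_i)$. By
Cheeger--Colding \cite{ChCo}, the Riemannian volume of $\eta$ converges
to Hausdorff measure, and almost every point of the limit has Euclidean
tangent cones. By \eqref{eq:ac}, the measures $dV$ subconverge to a
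nonzero absolutely continuous measure. Choose a point of its support
with Euclidean tangent cones.

We apply the theorem of Liu--Sz\'ekelyhidi \cite[Theorem~1.4]{LS}. It
says that if $\Ric>-\eps$ and $B(p,1/\eps)$ is $\eps$-close to a
Euclidean ball, then $B(p,1)$ has a holomorphic chart that is almost a
Gromov--Hausdorff isometry onto its image, and a K\"ahler potential close
to $d(p,\cdot)^2$. At a small fixed scale, this gives for large $j$ a
holomorphic coordinate ball $\mathbb B=\{|y|<1\}\subset X$ on which
$\eta=\ddc\psi_0$ with $|\psi_0|\le C$. The Cheng--Yau gradient estimate
gives $\ddc|y|^2\le C\eta$ there. Each ball $\mathbb B_r=\{|y|<r\}$
therefore contains an $\eta$-ball of fixed radius about the chosen
point, and $\Vol\mathbb B_r\ge c(r)$.

The function $H:=\log(\lambda/\eta^n)$ is bounded above on $\mathbb B$,
and $H+\psi_0$ is plurisubharmonic. Jensen's inequality bounds it in
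$L^1(\lambda)$. The Chern--Levine--Nirenberg inequality \cite{Demailly}
then gives $\int_{\mathbb B_{1/2}}|H|\,\eta^n\le C$. Together with
\eqref{eq:ac}, this shows:
\begin{equation}\label{eq:ac2}
 E\subset\mathbb B_{1/2},\quad\Vol E\ge c\quad\Longrightarrow\quad
 \lambda(E)\ge c'.
\end{equation}

\step{Step 3: The sections.}
Trivialize $K_X+k_0L$ on $\mathbb B$ so that $\psi=\psi_0$. Let $\xi$ be
a cutoff in $\mathbb B$, equal to one on $\mathbb B_{3/4}$. For a fixed
large $m$, the weight $m\psi+(n+1)\xi\log|y|^2$ has curvature at least
$\eta$. H\"ormander's theorem gives sections $v_0,\dots,v_n$ of
$K_X+m(K_X+k_0L)$. Their coefficients are uniformly bounded on
$\mathbb B_{1/2}$, with $v_0=1+O(|y|^2)$ and $v_i=y_i+O(|y|^2)$. On a
fixed ball $\mathbb B_r$, the functions $v_i/v_0$ are bounded and their
Jacobian has modulus at least $\frac12$.

Let $s_i$ be a common constant multiple of $v_i\sigma_0^{m+1}$, with
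$\sup\rho=1$. These are sections of $kL$ with $k:=(2m+1)k_0$. By (S1),
$\|\log\rho\|_1\le C$. So $\rho\ge c$ on a set $E\subset\mathbb B_r$ with
$\Vol E\ge c$. On $E$ we have $|J|^2dV\ge c\,d\lambda$, and
\eqref{eq:ac2} gives $\|J\|_2\ge c$.
\end{proof}

\section{The limit variety}\label{sec:variety}

Fix the sections of Proposition~\ref{prop:map}. Let $\sigma$ be the
multiple of $\sigma_0$ for which $s:=\sigma J$ has $\sup|s|=1$ at time
$t_j$. Thus $s\in H^0(k_1L)$ with $k_1:=k_0+(n+1)k$. From now on we work
at times $t_j+\tau$ with $|\tau|\le T$, and constants may depend on $T$.
By \eqref{eq:FS} and Lemma~\ref{lem:potential}, $c\le\|J\|_2\le C$.
Proposition~\ref{prop:sections} and (S1) give
\begin{equation}\label{eq:basic}
 \sup(\rho+|s|)+\|\log\rho\|_1+\|\log|s|\|_1+\|\log|J|\|_1
 +\int|\sigma|^{2a}|s|^4\le C .
\end{equation}

\begin{proposition}\label{prop:variety}
After passing to a subsequence, there are a connected smooth affine
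variety $U$, an \'etale map $z:U\to\C^n$, an exhaustion $U_j\Subset U$,
and holomorphic embeddings $\Phi_j:U_j\to X$ with
$z_i=(s_i/s_0)\circ\Phi_j$, such that
\begin{equation}\label{eq:tight}
 \lim_{K\uparrow U}\ \limsup_{j\to\infty}\ \sup_{|\tau|\le T}
 \Vol\bigl(X\setminus\Phi_j(K)\bigr)=0 .
\end{equation}
Identify $U_j$ with its image, and put
\[
 \vp_j(\tau):=-\tfrac1k\log|s_0|^2,\qquad
 F:=\log(\omega^n/\omega_0^n),\qquad u:=\tr_\omega\omega_0 .
\]
For every compact $K\subset U$ and all large $j$, on $K\times[-T,T]$,
\begin{equation}\label{eq:localbounds}
 |\vp_j|+|\log\rho|+|\log|s||\le C,\qquad \int_Ke^{aF}\le C,\qquad
 \int_{-T}^T\!\int_Ku\,d\lambda\,d\tau\le C .
\end{equation}
The functions $\log|s|^2+k_1\vp_j$ and $\log|\sigma|^2-F+k_0\vp_j$ are
pluriharmonic and uniformly bounded on $K$.
\end{proposition}
Note that $\ddc\vp_j=\Phi_j^*\omega(t_j+\tau)$ and
$\partial_\tau\vp_j=S$.
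\begin{proof}
\step{Step 1: Convergence of the covers.}
Let $f_j:=[s_0:\dots:s_n]$. The divisor $\{s=0\}$ contains the base locus
and the ramification locus of $f_j$. Its preimage in the graph of $f_j$
has dimension $n-1$. By B\'ezout's theorem, the image of this preimage
in $\PP^n$, together with the hyperplane at infinity, lies in a
hypersurface $\{P_j=0\}$ of fixed degree $d$. Over the complement, $f_j$
is an unramified covering of bounded degree.

Normalize $P_j$ and assume $P_j\to P\ne0$. The affine variety
$Y:=\PP^n\setminus\{P=0\}$ has an exhaustion by connected open sets
$Y_l\Subset Y$ with $\pi_1(Y_l)\cong\pi_1(Y)$. This group is finitely
generated, so $Y$ has only finitely many coverings of each degree. After
passing to a subsequence, there is one finite covering
$\widetilde U\to Y$ that is isomorphic to $f_j$ over $Y_l$ for all
$j\ge j(l)$. By the Riemann existence theorem, $\widetilde U$ is affine.
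The isomorphisms are the maps $\Phi_j$.

By \eqref{eq:FS} and \eqref{eq:basic}, for all $E\subset X$ and $M>0$,
\begin{equation}\label{eq:ac3}
 \Vol E\le Ce^M\int_E\chi^n+C/M .
\end{equation}
The Fubini--Study volume of $\PP^n\setminus Y_l$ tends to zero. Hence
\eqref{eq:tight} holds with $\widetilde U$ in place of $U$.

\step{Step 2: One component carries the volume.}
Let $v:=\log(|P_j(s_0,\dots,s_n)|^2/\rho^d)$. It is bounded above and is
a difference of two functions with Laplacian at least $-C$. So $\Delta v$
has bounded total variation, and $\int_{\{v>-M\}}|\nabla v|^2\le CM$.
The function $\xi:=\min\{1,(1+v/M)_+\}$ thus has
$\|\nabla\xi\|_2^2\le C/M$. For large $j$ its support lies over a fixed
$Y_l$, and $\xi\to1$ on compact sets as $M\to\infty$.

Multiply $\xi$ by the indicator function of a component of
$\widetilde U$ and apply \eqref{eq:sob}. We find that the share of this
component in the volume is asymptotically $0$ or $1$, uniformly for
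$|\tau|\le T$. By continuity in $\tau$, the alternative does not depend
on $\tau$. After passing to a subsequence, one component $U$ satisfies
\eqref{eq:tight}.

\step{Step 3: Local bounds.}
We have $\vp_j\ge-C$, and $\int_K\omega\wedge\omega_0^{n-1}\le C$ because
$\int_X\omega\wedge\chi^{n-1}\le C$. By \eqref{eq:basic},
\eqref{eq:tight} and \eqref{eq:ac3}, we have $\rho\ge c$ and $|s|\ge c$
on a set of Lebesgue measure at least $c$ in a fixed compact set. There
$\vp_j\le C$, since $\rho=|s_0|^2(1+|z|^2)$. As $U$ is connected, the
bound on $\Delta_0\vp_j$ in $L^1_{\rm loc}$ now bounds $\vp_j$ in
$L^1_{\rm loc}$. The sub-mean value inequality bounds $\vp_j$ from
above, and so $\rho\ge c$ on $K$.

The functions $s^k/s_0^{k_1}$ are holomorphic, nowhere zero and locally
bounded, and no subsequence tends to zero. By Hurwitz's theorem they are
locally bounded away from zero. This proves the claims about $|s|$.
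Those about $|\sigma|=|s|/|J|$ follow from
$|J|^2=c\,e^{-F-(n+1)k\vp_j}$. The bound for $e^{aF}$ is then contained
in \eqref{eq:basic}. The last bound in \eqref{eq:localbounds} is
\eqref{eq:adjoint} for the sections $Js_0,\dots,Js_n$.
\end{proof}

\section{The limit potential}\label{sec:potential}

\subsection{Estimates outside a set of small volume}

Fix $\tau\in[-T,T]$; the constants below do not depend on it. Write
$S=v+e$ as in Lemma~\ref{lem:scalar}, and solve $\Delta h=e-\av e$ with
$\av h=0$. Since $\|\ddc h\|_2=\|\Delta h\|_2$,
\begin{equation}\label{eq:h}
 \|h\|_2+\|\nabla h\|_2+\|\ddc h\|_2\longrightarrow0
 \qquad(j\to\infty).
\end{equation}
Put $\kappa:=k_0+8k_1$ and
\[
 G:=\log|\sigma|^2+h+8\log|s|^2,\qquad
 \beta=\ddc G=-\Ric-\kappa\omega+\ddc h .
\]
The function $b:=-\tr\beta=v+\kappa n+\av e$ is bounded.

\begin{lemma}\label{lem:gradient}
On every compact $K\subset U$ we have $|G|\le C$ and
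\begin{equation}\label{eq:crude}
 \int_K\bigl(u^2+|\nabla G|^4+|\nabla\vp_j|^4\bigr)\le C .
\end{equation}
There are sets $E_j$ with $\Vol E_j\to0$ such that, on $K\setminus E_j$,
\[
 |h|\le1,\qquad|\nabla G|\le C,\qquad
 C^{-1}\omega_0\le\omega\le C\omega_0 .
\]
\end{lemma}
\begin{proof}
\step{Step 1: Integral bounds.}
The functions $\log|\sigma|^2+h$ and $\log|J|^2-h$ have bounded means and
Laplacians at least $-C$. By (S1) both are bounded above. Their sum is
$\log|s|^2$. Hence $|G|\le C$ on $K$, and $w:=e^{G/2}\le C|s|^8$ on $X$.
Define
\[
 P:=w|\nabla G|^2,\qquad Y:=c_0\,w\rho^3\tr_\omega\chi,\qquad Q:=1+P+Y,
\]
with $c_0>0$ so small that $c_0\rho^3\le1$. These functions are $C^2$ on
$X$. By \eqref{eq:L4}, $\|P\|_2\le C$. The same inequality for
$8\log|s_0|^2$ gives the bound for $|\nabla\vp_j|^4$.

The Chern--Lu inequality gives
$\Delta\log\tr\chi\ge-|\Ric|-2\tr\chi$, and
$\Delta\log\rho=\tr\chi-kn$. Therefore
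\begin{equation}\label{eq:Y}
 \Delta Y\ge Y(\tr\chi-|\Ric|-C).
\end{equation}
Integrate, and use $Y\le C\tr\chi$ and \eqref{eq:ric}. This gives
$\|Y\|_2\le C$ and proves \eqref{eq:crude}.

\step{Step 2: A differential inequality.}
Bochner's formula gives
\[
 \Delta P=w\bigl|G_{pq}+\tfrac12G_pG_q\bigr|^2+w|\beta|^2
 +w(\Ric+\beta)(\nabla G,\nabla G)
 -2\dv(bw\nabla G)-2b^2w+\tfrac12bP,
\]
where $\dv(f\nabla G):=\langle\nabla f,\nabla G\rangle+f\Delta G$. We have
$\Ric+\beta=-\kappa\omega+\ddc h$ and
$Y|\beta|\le w|\beta|^2+Y\tr\chi$. Adding \eqref{eq:Y}, we obtain
\[
 \Delta Q\ge-2\dv(bw\nabla G)-(C+|\ddc h|)\,Q,\qquad
 |bw\nabla G|^2\le CQ .
\]

\step{Step 3: Moser iteration in the limit.}
Put $Q_N:=\min\{Q,N\}$ and test with $Q_N^{2p-1}$, where $p\ge1$. By
\eqref{eq:sob}, \eqref{eq:h} and $\|Q\|_2\le C$,
\[
 \|Q_N^p\|_{2\gamma}^2\le Cp^2\int Q\,Q_N^{2p-1}+o(1)
 \qquad(j\to\infty).
\]
Let $\nu$ be any weak limit of the distributions of $Q$ on $[1,\infty)$.
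Its second moment is at most $C$. For fixed $N$ the integrand on the
right is uniformly integrable. Letting $j\to\infty$ and then
$N\to\infty$ gives
\[
 \Bigl(\int x^{2p\gamma}d\nu\Bigr)^{1/\gamma}\le Cp^2\int x^{2p}d\nu .
\]
Iteration from $p=1$ shows that $\nu$ is supported in a fixed interval
$[1,C_1]$. Put $E_j:=\{Q>C_1+1\}\cup\{|h|>1\}$. On $K\setminus E_j$ the
quantities $|\nabla G|$, $u$ and $|F|$ are bounded, which is the claim.
\end{proof}

\subsection{Regularity of the limit and uniform convergence}

By \eqref{eq:localbounds} and Lemma~\ref{lem:potential}, we may assume
that $\vp_j(\tau)\to\vp_\infty(\tau)$ in $L^1_{\rm loc}(U)$ for every
$\tau\in\R$, with $\vp_\infty(\tau)$ plurisubharmonic. Put
$\omega_j:=\ddc\vp_j$ and $\omega_\infty:=\ddc\vp_\infty$.

\begin{proposition}\label{prop:limit}
On every $K\times[-T,T]$, the convergence $\vp_j\to\vp_\infty$ is
uniform. The limit is Lipschitz in $\tau$ and bounded in $C^{2,\beta}(K)$
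for some $\beta\in(0,1)$, and $\omega_\infty\ge c\,\omega_0$.
\end{proposition}
\begin{proof}
In Steps 1--3 we fix $\tau$ and pass freely to subsequences. We may take
for $K$ a connected smooth domain of volume at least $\frac12$.

\step{Step 1: The volume forms.}
Put $H_j:=G-h$. It differs from $F-\kappa\vp_j$ by a bounded
pluriharmonic function. Choose $M$ with $|G|\le M-2$ on $K$. On
$\{|H_j|<M\}$ the measures $dV$ and $d\lambda$ are comparable. We have
$|\nabla_0f|^2\le\tr_0\omega\,|\nabla f|^2$ for every $f$, and
$\int_K\tr_0\omega\,d\lambda\le C$. By \eqref{eq:h} and \eqref{eq:crude},
\[
 \int_{K\cap E_j\cap\{|H_j|<M\}}|\nabla_0H_j|\,d\lambda
 \le C\Bigl(\int_{K\cap E_j}|\nabla G|^2+\|\nabla h\|_2^2\Bigr)^{1/2}
 \longrightarrow0 .
\]
On $K\setminus E_j$, the gradient $\nabla_0H_j$ is a bounded function
plus a term tending to zero in $L^1$. So the truncations of $H_j$ at
$\pm M$ converge in $L^1(K,\lambda)$ to a function $H_\infty$ with
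$|\nabla_0H_\infty|\le C$.

The set $\{M-1<|H_j|<M\}$ lies in $E_j$, so its Lebesgue measure tends
to zero. As $H_\infty$ is continuous and $K$ is connected, either
$|H_\infty|\le M-1$ or $|H_\infty|\equiv M$. The second case is
impossible because $\lambda(K\setminus E_j)\ge c$. It follows that
$\lambda(K\cap E_j)\to0$ and that $F$ converges in measure to a bounded
function $F_\infty$. Moreover $F_\infty-\kappa\vp_\infty$ is Lipschitz,
and $\omega_\infty\ge c\,\omega_0$.

\step{Step 2: The metrics.}
Let $\zeta\ge0$ be a test function in a coordinate ball, and let
$\vp^\delta$ be a mollification of $\vp_\infty$, with
$\omega^\delta:=\ddc\vp^\delta\ge0$. Then
\[
 \int\zeta\,(\omega^\delta-\omega_j)\wedge\omega_j^{n-1}
 =\int(\vp^\delta-\vp_j)\,\ddc\zeta\wedge\omega_j^{n-1}.
\]
The right side is at most $C\int_K|\vp^\delta-\vp_j|\,u\,dV$, and $E_j$
contributes $o(1)$ to this by \eqref{eq:crude}. Therefore
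\begin{equation}\label{eq:onesided}
 \limsup_j\int_{K\setminus E_j}\zeta e^{F_\infty}
 (\tr_{\omega_j}\omega^\delta-n)\,d\lambda
 \le C_\zeta\|\vp^\delta-\vp_\infty\|_{L^1(\lambda)} .
\end{equation}
Letting $\delta\to0$ shows first that $\omega_\infty\le C\omega_0$. It
then shows that \eqref{eq:onesided} holds with $\omega_\infty$ in place
of $\omega^\delta$ and $0$ on the right. The same inequality holds with
$\tr_{\omega_\infty}\omega_j$ in place of $\tr_{\omega_j}\omega_\infty$,
because weak limits of $\mathbf 1_{K\setminus E_j}\omega_j$ are at most
$\omega_\infty$. Add the two inequalities. Since $x+x^{-1}-2>0$ for
positive $x\ne1$, we get $\omega_j\to\omega_\infty$ in measure. Hence
$\omega_\infty^n=e^{F_\infty}\omega_0^n$ almost everywhere.

Now $\vp_\infty\in W^{2,p}_{\rm loc}$ for all $p$, so $F_\infty$ is
Lipschitz. On the compact range of the complex Hessian, $\log\det$ agrees
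with a concave uniformly elliptic operator, namely the infimum of its
tangent planes at points of that range (compare \cite{Wang}).
Caffarelli's theorem for such operators with H\"older right side
\cite[Theorem~8.1]{CaCa} gives the $C^{2,\beta}$ bound.

\step{Step 3: Uniform convergence in space.}
Hartogs' lemma gives $\limsup_j\sup_K(\vp_j-\vp_\infty)\le0$. For the
lower bound, let $x\in K$. By Taylor's formula there is a holomorphic
polynomial $p$ with $2\re p\le\vp_\infty$ on a ball of fixed radius about
$x$, with equality at $x$. Let $\xi$ be a cutoff in this ball, equal to
one near $x$. For a fixed large $l_0$ and any $l>l_0$, the weight
\[
 \Psi:=lk\vp+l_0\log\rho+n\,\xi\log|z-z(x)|^2
\]
on $lkL$ has curvature at least $\chi+(l-l_0)k\omega$, and
$\Psi\le lk\vp+C$. Apply H\"ormander's theorem to
$\bar\partial(\xi e^{lkp}s_0^l\,dz)$. For fixed $l$ and large $j$, the
integral of $e^{lk(2\re p-\vp_j)}$ over the ball is at most $C$, by
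bounded convergence. We obtain $\Omega\in H^0(K_X+lkL)$ with
$\|\Omega\|_2\le C$ and coefficient $e^{lkp(x)}$ at $x$. Here $C$ does
not depend on $l$ or $x$.

Put $v:=(|\sigma|^2|s|^{4/a}|\Omega|^2)^{a/(1+a)}$. The Ricci terms
cancel in $\Delta\log v$, so $\Delta v\ge-Clv$. H\"older's inequality and
\eqref{eq:basic} give $\|v\|_1\le C$. By (S2), $\sup v\le Cl^n$. At $x$,
the product $|\sigma|^2|\Omega|^2$ is comparable to
$e^{lk(\vp_\infty-\vp_j)}$. Thus
\[
 \limsup_j\sup_K(\vp_\infty-\vp_j)\le C\,l^{-1}\log l .
\]
Now let $l\to\infty$.

\step{Step 4: The time variable.}
Lemma~\ref{lem:potential} makes the convergence uniform in $\tau$. Since
$dV\ge c\,d\lambda$ off $E_j$ and $\lambda(K\cap E_j)\to0$,
Lemma~\ref{lem:scalar}(ii) gives
$|\vp_\infty(\tau+h)-\vp_\infty(\tau)|\le Bh$.
\end{proof}

\section{Local regularity}\label{sec:local}

This section is local. A \emph{solution} is a smooth function $\vp$ on an
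open subset of $\C^n\times\R$ with $g:=(\vp_{p\bar q})>0$ and
$\partial_t\vp=S=-\Delta F$, where $F:=\log\det g$. We put
$dV:=e^Fd\lambda$ and $u:=\tr_\omega\omega_0$.

\begin{theorem}[Local regularity]\label{thm:local}
Let $\vp_j$ be solutions on $O\times I$, where $O\subset\C^n$ and
$I\subset\R$ are bounded open sets. Assume that, for a constant $A$:
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item $\|f\|_{2\gamma}^2\le A\|\nabla f\|_2^2$ for all
$f\in C^\infty_c(O)$, at all times;
\item $\displaystyle\sup_{t\in I}\int_O\bigl(|\Ric|^2+u^2+|\nabla\vp_j|^4
+e^{aF}\bigr)dV+\int_I\!\int_Ou\,d\lambda\,dt\le A$;
\item $\vp_j$ converges uniformly to a function $\vp_\infty$ that is
Lipschitz in $t$ and bounded in $C^{2,\beta}(O)$, with
$\ddc\vp_\infty\ge\omega_0/A$.
\end{enumerate}
Then $\vp_j\to\vp_\infty$ in $C^\infty_{\rm loc}(O\times I)$.
\end{theorem}

The bounds in (H2) are not scale invariant. The proof tolerates this,
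because they may deteriorate by any fixed power of the scale.

\subsection{Linearization near a quadratic potential}

Write $Q_r:=B_r\times(-r^4,r^4)$ and $\vp=|z|^2+\psi$. If $x_i$ are the
eigenvalues of $g$, put
\[
 D:=\tr_0\omega+u-2n=\sum_i(x_i-1)^2/x_i .
\]
Then $|F-\Delta_0\psi|\le D$ and $|g-\mathrm I|+|g^{-1}-\mathrm I|\le
C(D^{1/2}+D)$. The K\"ahler identity
$\partial_{\bar q}g^{p\bar q}=-g^{p\bar q}F_{\bar q}$ puts the flow in the
form
\begin{equation}\label{eq:div}
 \partial_t\psi=\partial_p\partial_{\bar q}g^{p\bar q}-|\nabla F|^2 .
\end{equation}
Equivalently,
\begin{equation}\label{eq:lin}
 \partial_t\psi+\Delta_0^2\psi
 =\partial_p\partial_{\bar q}E^{p\bar q}-|\nabla F|^2,\qquad
 E:=g^{-1}+g-2\mathrm I,\qquad|E|\le D .
\end{equation}

\begin{lemma}\label{lem:flat}
Given $A$ and $N$, the following holds for small $\eps>0$. Put
$R:=|\log\eps|$ and $\delta:=\eps^{1/(2n+8)}$. Let $\vp=|z|^2+\psi$ be a
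solution on $Q_R$ that satisfies \textup{(H1)}, and \textup{(H2)} with
$\eps^{-N}$ in place of $A$. Suppose that
\[
 \int_{Q_R}|\psi|\,d\lambda\,dt\le R^N\eps,\qquad
 \sup_{Q_R}|\psi|\le R^N\delta .
\]
Then
\begin{equation}\label{eq:flat}
 \int_{Q_1}\bigl(D+|\nabla F|^2\bigr)\,d\lambda\,dt\le\delta^{1/9}\eps,
 \qquad\sup_{Q_1}|\psi|\le2\eps^{1/(2n+7)} .
\end{equation}
\end{lemma}
\begin{proof}
We write $x\lesssim y$ or $x=O(y)$ for $|x|\le CR^Cy$. In Steps 1 and 2,
$\zeta$ is the square of a spacetime cutoff between two cylinders whose
radii differ by one, and $\iint$ is taken with respect to $d\lambda\,dt$
over its support.

\step{Step 1: A Caccioppoli inequality.}
Testing \eqref{eq:lin} with $\zeta$ gives
\begin{equation}\label{eq:P}
 \iint\zeta|\nabla F|^2\lesssim\eps+\iint D .
\end{equation}
Next test \eqref{eq:div} with $\zeta\psi$, after replacing $g^{-1}$ by
$g^{-1}-\mathrm I$. The main term is
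$\zeta\psi_{p\bar q}(g^{p\bar q}-\delta_{pq})=-\zeta D$. Integrate the
terms containing $\zeta_p\psi_{\bar q}$ by parts once more, using the
K\"ahler identity. This gives
\[
 \iint\zeta D\lesssim\iint\Bigl(\psi^2+|\psi|(D^{1/2}+D)
 +\delta\zeta|\nabla F|^2+|\psi|(\zeta u)^{1/2}|\nabla F|\Bigr).
\]
We have $\psi^2\lesssim\delta|\psi|$ and $u\lesssim1+D$. Young's
inequality with weight $\delta^{1/2}$, together with \eqref{eq:P}, yields
\[
 \iint\zeta D\lesssim\delta^{1/2}\Bigl(\eps+\iint D\Bigr).
\]
By (H2) and an integration by parts in $\tr_0\omega$, the integral of $D$
over $Q_{R-1}$ is $O(\eps^{-N})$. A fixed number of iterations therefore
gives
\begin{equation}\label{eq:D}
 \int_{Q_{R/2}}D\,d\lambda\,dt\lesssim\delta^{1/2}\eps .
\end{equation}

\step{Step 2: The set $\mathcal B:=\{D>1\}$.}
We claim that on $Q_{R/3}$,
\begin{equation}\label{eq:small}
 \int\bigl(D+\psi^2+|\nabla_0\psi|^2\bigr)d\lambda\,dt
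 +\int\bigl(|\nabla\psi|^2+(1+u)\mathbf 1_{\mathcal B}\bigr)dV\,dt
 \lesssim\delta^{1/2}\eps .
\end{equation}
Put $m_i:=\omega^i\wedge\omega_0^{n-i}/\omega_0^n$. We have
\[
 \omega^i-\omega_0^i-i\,(\omega-\omega_0)\wedge\omega_0^{i-1}
 =\ddc\psi\wedge\sum_{l<i}(\omega^l-\omega_0^l)\wedge\omega_0^{i-1-l}.
\]
Multiply by $\zeta\omega_0^{n-i}$ and move $\ddc$ onto $\zeta$. The
density on the left is at least $m_i\mathbf 1_{\mathcal B}-CD$. So
\[
 \iint\zeta m_i\mathbf 1_{\mathcal B}\lesssim
 \iint\Bigl(D+\psi^2+\sum_{l<i}m_l\mathbf 1_{\mathcal B}\Bigr).
\]
As $m_0\mathbf 1_{\mathcal B}\le D$, induction on $i$ bounds all these
integrals by $O(\delta^{1/2}\eps)$. Note that
$(1+u)\,dV=(m_n+nm_{n-1})\,d\lambda$. The two gradient terms follow by
integration by parts, since $\Delta\psi=n-u$ and
$|\Delta_0\psi|\lesssim D^{1/2}+D$. This proves \eqref{eq:small}.

\step{Step 3: A Gaussian-weighted volume.}
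Let $\xi(z)$ be a cutoff supported in $B_{R/3}$ and equal to one on
$B_{R/4}$. From now on put
\[
 k:=\delta^{-1/8},\qquad\kappa:=k-1,\qquad
 \zeta:=e^{-|z|^2}\xi^8,\qquad w=e^G:=\zeta e^{-k\psi} .
\]
Call a function of $t$ \emph{negligible} if its $L^1$ norm on $(-2,2)$ is
$O(\eps)$. We write $\approx$ and $\preceq$ for equality and inequality up
to negligible terms. There are three sources of such terms.
\begin{itemize}
\item The spatial integrals in \eqref{eq:small}, multiplied by $k^3$.
\item Integrals in $d\lambda$ that are linear in the derivatives of
$\psi$, with smooth compactly supported coefficients that are $O(1)$
together with their derivatives. Here we integrate by parts.
\item Terms containing a derivative of $\xi$. They carry the factor
$e^{-R^2/16}$, which is smaller than every power of $\eps$, and the
other factors are controlled by (H2).
\end{itemize}
Put $\mathcal Q:=k^2(D+\psi^2+|\nabla_0\psi|^2)$. In each expansion below
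we expand off $\mathcal B$ and estimate the original integrand on
$\mathcal B$ separately. Extending the explicit terms over $\mathcal B$
costs $O(\mathcal Q)$.

Off $\mathcal B$ we have $we^F=\zeta(1-k\psi+\Delta_0\psi)+O(\mathcal Q)$.
Hence
\begin{equation}\label{eq:a}
 \int w\,dV\approx\int\zeta\,d\lambda-k\int\zeta\psi\,d\lambda .
\end{equation}
Next, $\int wS\,dV=-\int F\Delta w\,dV$. Off $\mathcal B$,
$Fe^F\Delta w=\Delta_0\psi\,\Delta_0\zeta+O(\mathcal Q)$. On $\mathcal B$
we use $|\Delta w|\lesssim k^2(1+u+|\nabla\psi|^2)$. Where $|F|\le R^2$,
we apply \eqref{eq:small}. Where $|F|>R^2$, we apply Cauchy--Schwarz,
(H2), and
$\int_{\{|F|>R^2\}}F^2dV\lesssim\eps^{-N}e^{-aR^2/2}$. Thus
\begin{equation}\label{eq:b}
 k\int wS\,dV\approx-k\mathcal L,\qquad
 \mathcal L:=\int\psi\,\Delta_0^2\zeta\,d\lambda .
\end{equation}
The main estimate is
\begin{equation}\label{eq:c}
 \int S\Delta w\,dV\preceq-k\mathcal L-k\int wS\,dV .
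\end{equation}
We prove it in Step 4. Granting it, we have
\[
 \frac d{dt}\int w\,dV=\int S\Delta w\,dV-k\int wS\,dV
 \preceq k\mathcal L .
\]
Multiply by a cutoff $\vartheta(t)\ge0$, supported in $(-2,2)$ and equal
to one on $(-1,1)$. Integrate, use \eqref{eq:a}, and divide by $k$:
\[
 \iint\psi\,(\vartheta'\zeta-\vartheta\Delta_0^2\zeta)\,d\lambda\,dt
 \le O(\eps/k).
\]
By \eqref{eq:lin} and \eqref{eq:D}, the left side equals
$\iint\vartheta\zeta|\nabla F|^2d\lambda\,dt+O(\delta^{1/2}\eps)$. This
proves the first inequality in \eqref{eq:flat}.

\step{Step 4: Proof of \eqref{eq:c}.}
Up to derivatives of $\xi$, the form $\ddc G$ equals
\[
 \beta_0:=-k\omega+\kappa\omega_0=-\omega-\kappa\,\ddc\psi .
\]
Bochner's formula for the forms $dz_p$ gives
\[
 \Delta u=\langle\Ric,\omega_0\rangle+\Gamma,\qquad
 \Gamma:=\sum_p|\nabla dz_p|^2,\qquad|\nabla u|^2\le u\Gamma .
\]
So $\int\tr\beta_0\,\Delta w=\kappa\int w(\langle\Ric,\omega_0\rangle
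+\Gamma)$. In \eqref{eq:id2} the terms $\langle\Ric,\omega_0\rangle$
cancel, and we are left with
\[
 \int S\Delta w\approx
 \int w\bigl[(\tr\beta_0)^2+|\beta_0|^2-kS-\kappa\Gamma\bigr]-N(w).
\]

To bound $N(w)$ from below, let $V^p:=g^{p\bar q}z_q$. Then
$\nabla_pV^q=g^{q\bar p}$, and
\[
 N(w)\ge2\re\int w_{pq}V^pV^q-\int w|V|^4
 =-2\re\int w_qZ^q-\int w|V|^4,
\]
where $Z^q:=uV^q+V^pg^{q\bar p}$. Note that $|V|\le Ru^{1/2}$ and
$|Z|\le2Ru^{3/2}$. It remains to show that
\begin{equation}\label{eq:F}
 \int\mathcal F\,dV-\kappa\int w\Gamma\,dV\preceq-k\mathcal L,\qquad
 \mathcal F:=w\bigl[(\tr\beta_0)^2+|\beta_0|^2+|V|^4\bigr]+2\re w_qZ^q .
\end{equation}

Off $\mathcal B$ we have $\tr\beta_0=-n-\kappa\Delta_0\psi+O(kD)$ and
$|\beta_0|^2=n+2\kappa\Delta_0\psi+O(k^2D)$. Up to $O(\mathcal Q)$, and up
to terms linear in $\ddc\psi$ with coefficients independent of $k$,
\[
 \mathcal Fe^F=w\bigl(n(n+1)+|z|^4\bigr)+2(n+1)\re\sum_qz_qw_q
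 +2(n+1)k\,\zeta\Delta_0\psi .
\]
The integral of the right side in $d\lambda$ is
\[
 \int w\bigl(|z|^4-n(n+1)\bigr)d\lambda
 +2(n+1)k\int\psi\,\Delta_0\zeta\,d\lambda .
\]
Insert $w=\zeta-k\zeta\psi+O(\mathcal Q)$, and use
\begin{gather*}
 \int_{\C^n}e^{-|z|^2}\bigl(|z|^4-n(n+1)\bigr)d\lambda=0,\qquad
 \Delta_0e^{-|z|^2}=(|z|^2-n)\,e^{-|z|^2},\\
 \Delta_0^2e^{-|z|^2}=\bigl(|z|^4-2(n+1)|z|^2+n(n+1)\bigr)e^{-|z|^2}.
\end{gather*}
This shows that the integral of $\mathcal F\,dV$ over the complement of
$\mathcal B$ is $\approx-k\mathcal L$.

Let $M=M(n)$ be large. On $\mathcal B\cap\{u\le M\}$ we have
$\mathcal F\lesssim k^2(1+|\nabla\psi|^2)$, which is negligible. On
$\{u>M\}$ we have $0.9\,\kappa u\le\tr\beta_0\le\kappa u$ and
$|\beta_0|\le\kappa u$. Since $R^4$ is much smaller than $\kappa$,
\begin{equation}\label{eq:largeu}
 \mathcal F\le w\bigl(2\kappa^2u^2+R^4u^2+4Ru^{3/2}|\nabla G|\bigr)
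 \le w\bigl(\tfrac94\kappa^2u^2+\tfrac14\kappa u|\nabla G|^2\bigr).
\end{equation}
This is absorbed by $\Gamma$. Indeed, put $b:=(\sqrt u-\sqrt{2n})_+^2$,
so that $|\nabla b|^2\le b\Gamma$. Then
\[
 \int wb\,(\Delta G+|\nabla G|^2)=-\int w\langle\nabla b,\nabla G\rangle
 \le\int w\bigl(\tfrac78b|\nabla G|^2+\tfrac27\Gamma\bigr).
\]
We have $\tr\beta_0\ge0$ on the support of $b$, and $b\ge0.9\,u$ on
$\{u>M\}$. Hence
\[
 \int_{\{u>M\}}w\bigl(2.8\,\kappa^2u^2+0.39\,\kappa u|\nabla G|^2\bigr)
 \preceq\kappa\int w\Gamma .
\]
With \eqref{eq:largeu}, this proves \eqref{eq:F} and hence \eqref{eq:c}.

\step{Step 5: The uniform bound.}
By \eqref{eq:lin}, \eqref{eq:P} and \eqref{eq:D}, we have
$\int f\psi(t)\,d\lambda\lesssim\eps\|f\|_{C^4}$ for every
$f\in C_c^\infty(B_4)$ and \emph{every} $|t|\le1$. Put
$r:=\eps^{1/(2n+7)}$. The mollification of $\psi(t)$ at scale $r$ is then
$O(r^3)$ on $B_3$.

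For $x\in B_2$, the function $v:=\psi+|z-x|^2$ is plurisubharmonic. It
follows that $v\le Cr^2$ on $B_{2r}(x)$ and
$\sup_{B_r(x)}v\ge-Cr^2$. In particular $\psi\le r$ on $B_2$. The
uniform exponential integrability of such normalized plurisubharmonic
functions \cite{Hormander} bounds the mean of $e^{-cv/r^2}$ on $B_r(x)$.
Thus $B_2\cap\{\psi<-r\}$ has Lebesgue measure at most $Ce^{-c/r}$. By
(H2) and H\"older's inequality, its $dV$-measure is smaller than every
power of $\eps$.

For $x\in B_1$, the function $f:=-\psi-r-|z-x|^2$ has $\Delta f=-n$ and
is negative near $\partial B_1(x)$. The estimate (S4), which here follows
from (H1), gives $f(x)\le r$. So $\psi\ge-2r$ on $Q_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

\step{Step 1: Iteration.}
Put $\alpha:=\beta/2$ and $\alpha':=\alpha/(2n+8)$. Take a point in a
compact subset of $O\times I$ as origin, and choose linear coordinates in
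which $\ddc\vp_\infty=\omega_0$ there. Let $\theta\in(0,1)$ be small and
put $r_m:=\theta^m$. We claim that for large $j$, uniformly in the
origin, there are real polynomials $q_m(z)$ of degree at most two with
\begin{equation}\label{eq:camp}
 \frac1{|Q_{r_m}|}\int_{Q_{r_m}}|\vp_j-q_m|\le r_m^{2+\alpha},\qquad
 \sup_{Q_{r_m}}|\vp_j-q_m|\le r_m^{2+\alpha'}
\end{equation}
for all $m\ge m_0$. We fix $\theta$ first, then $m_0$, then
$m_1\gg m_0$. By (H3), the claim holds for $m_0\le m\le m_1$ and large
$j$, with $q_m$ the Taylor polynomial of $\vp_\infty$.

Suppose that it holds up to some $m\ge m_1$. Then
$|q_{l+1}-q_l|\le C_\theta r_l^{2+\alpha}$ on $B_{r_l}$ for $l<m$. So
$\ddc q_m$ is close to $\omega_0$. Also \eqref{eq:camp} holds for $q_m$
at every radius in $[r_m,r_{m_0}]$, with an extra factor $C_\theta$.

Subtract the pluriharmonic part of $q_m$, and change coordinates linearly
so that the remaining part is $|z|^2$. Rescale space by $r_m$, time by
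$r_m^4$ and the potential by $r_m^2$. The equation and (H1) are
preserved, and (H2) loses a fixed power of $r_m$. The resulting solution
$|z|^2+\psi$ satisfies the hypotheses of Lemma~\ref{lem:flat} with
$\eps=r_m^\alpha$ and $N=N(n,\alpha)$. Moreover
$\|\psi\|_{L^1(Q_{1/2})}\le C\eps$, with $C$ independent of $\theta$.

The fundamental solution $\mathcal K$ of $\partial_t+\Delta_0^2$
satisfies $\|\mathcal K(t)\|_{L^1}\le C$ and
$\|D^2\mathcal K(t)\|_{L^1}\le Ct^{-1/2}$. By \eqref{eq:lin} and
\eqref{eq:flat}, we can write $\psi=\psi_1+\psi_2$ on $Q_1$, where
$\|\psi_2\|_{L^1(Q_1)}\le C\delta^{1/9}\eps$ and $\psi_1$ solves the
homogeneous equation. Interior estimates give a polynomial $p(z)$ of
degree at most two, with coefficients at most $C\eps$, such that
$|\psi_1-p|\le C\theta^3\eps$ on $Q_{2\theta}$. Therefore
\[
 \frac1{|Q_{2\theta}|}\int_{Q_{2\theta}}|\psi-p|
 \le C\theta^3\eps+C_\theta\delta^{1/9}\eps,\qquad
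 \sup_{Q_{2\theta}}|\psi-p|\le2\eps^{1/(2n+7)}+C\eps .
\]
Since $\alpha<1$ and $\eps^{1/(2n+7)}=o(\delta)$, this gives
\eqref{eq:camp} for $m+1$ when $\theta$ is small and $m_1$ is large.

By Campanato's criterion, the spatial Hessians $D^2\vp_j$ are uniformly
H\"older continuous in space and time on compact sets. The complex
Hessians are uniformly positive there.

\step{Step 2: Higher derivatives.}
The equation has the form
\[
 \partial_t\vp=-g^{p\bar q}g^{r\bar s}\vp_{p\bar qr\bar s}
 +g^{-1}*g^{-1}*g^{-1}*D^3\vp*D^3\vp .
\]
Where $\mathcal N:=|D^3\vp|+|D^4\vp|^{1/2}$ is bounded, so is
$\partial_t\vp$. Interpolation then makes $D^3\vp$ H\"older continuous in
space and time, and interior Schauder estimates \cite{EZ} bound all
derivatives.

Suppose that $\mathcal N$ is unbounded on a compact set. Maximize
$\mathcal N$ times the parabolic distance to the boundary of a slightly
larger set, and rescale so that $\mathcal N=1$ at the maximum point.
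After subtracting affine functions, the rescaled solutions subconverge
smoothly on $\C^n\times\R$. By Step 1 the limit has constant Hessian,
which contradicts $\mathcal N=1$. So all derivatives are locally bounded,
and the theorem follows.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Take $U$ and $\Phi_j$ from Proposition~\ref{prop:variety}.

\step{Smooth convergence and extremality.}
Let $O\Subset U$ be a coordinate ball. By \eqref{eq:ac3}, its volume is
at most $\frac12$ if it is small enough, so (S3) gives (H1). Condition
(H2) follows from \eqref{eq:ric}, \eqref{eq:localbounds} and
\eqref{eq:crude}. Condition (H3) is Proposition~\ref{prop:limit}. So
Theorem~\ref{thm:local} proves (I).

The integral of $\|\nabla\nabla S\|_2^2$ over $[t_j-T,t_j+T]$ tends to
zero. Hence every $\omega_\infty(\tau)$ is extremal, and the flow equation
becomes $\partial_\tau\omega_\infty=\mathcal L_W\omega_\infty$. The field
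$W$ depends naturally on the metric under biholomorphisms, so
$\partial_\tau W=\mathcal L_WW=0$, as in \cite[Section~2.3]{LWZ2}.
Lemma~\ref{lem:scalar}(i) gives $|S_\infty|\le B$. This proves (II).

\step{Volume and energy.}
By \eqref{eq:tight} no volume is lost. By Lemma~\ref{lem:scalar}(i), the
functions $S^2$ are uniformly integrable, so no Calabi energy is lost
either. Let $\Ca_\infty:=\lim\Ca(\omega(t))$. Along the path
$\vp(t)-\bar St$, the Mabuchi energy is $-t\Ca_\infty+o(t)$, and the
distance from a fixed potential is at most $t\Ca_\infty^{1/2}+o(t)$.
Inequality \eqref{eq:BB}, applied at any metric $\omega'$ in the class,
then gives $\Ca_\infty\le\Ca(\omega')^{1/2}\Ca_\infty^{1/2}$. This proves
(III).

\step{Gromov--Hausdorff limits.}
The Sobolev inequality gives $\Vol B(x,r)\ge cr^{2n}$ for $r\le1$, and
hence precompactness. Let $Z$ be a limit and let $\mu$ be a limit of the
measures $dV$ on it. After passing to a subsequence, the maps $\Phi_j$
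converge to a map $\iota:U\to Z$. By (I), a curve that leaves the image
of a ball in $U$, starting from its center, has length bounded below. So
$\iota$ is an injective open local isometry. By (III),
$\mu(Z\setminus\iota(U))=0$. The lower bound
$\mu(\overline{B(x,r)})\ge cr^{2n}$ now shows that $\iota(U)$ is dense and
that its complement has zero Hausdorff measure. This proves (IV).

\step{The section ring.}
Choose an $L^2$-orthonormal basis of $H^0(X,mkL)$ at time $t_j$. Its
elements are uniformly bounded by (S2). After division by $s_0^m$ they
subconverge to holomorphic functions on $U$. By \eqref{eq:tight}, the
limits are orthonormal in $L^2(U,e^{-mk\vp_\infty}dV_\infty)$. Take a
diagonal subsequence in $m$, and let $\mathcal R_m$ be their span. Then
$\dim\mathcal R_m=h^0(X,mkL)$, and $\mathcal R_m$ consists of all limits
of uniformly bounded sections. Products of bounded sections are bounded,
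so $\mathcal R_m\mathcal R_{m'}\subset\mathcal R_{m+m'}$. The ring is an
integral domain because $U$ is connected. This proves (V).\qed

\end{document}
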